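# Symmetries of subshifts: amenability, invariant measures and nilpotent subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Cyr and Kra that every minimal subshift of zero entropy has an amenable automorphism group. We prove that every subshift, and more generally every expansive homeomorphism, has a measure of maximal entropy preserved by all its automorphisms. This answers a question of Frisch and Tamuz. Both statements fail for $\mathbb Z^2$-subshifts. Finally, we embed every finitely generated virtually nilpotent group in the automorphism group of a minimal subshift of polynomial complexity. This answers the question of Cyr, Franks, Kra and Petite about the Heisenberg group.

## 1. Introduction

A $\mathbb Z^d$-subshift is a nonempty closed shift-invariant set $X\subset A^{\mathbb Z^d}$, with $A$ finite. "Subshift" alone means $d=1$, and $\sigma$ is the shift. The automorphism group $\operatorname{Aut}(X)$ is the countable discrete group of homeomorphisms of $X$ that commute with the shifts. Every automorphism $g$ of a subshift has a *range* $r$, meaning that $(gx)_0$ depends only on $x_{[-r,r]}$.

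Let $p_X(n)$ be the number of words of length $n$ in $X$. *Zero entropy* means $\log p_X(n)=o(n)$. *Polynomial complexity* means $p_X(n)=O(n^C)$ for some $C$.

Cabezas and Petite [CP] single out basic questions about symmetry groups of such systems: are they amenable, what are their subgroups, and how do they act? They show that for $d\ge2$ the normalizer of the shift action on a minimal zero-entropy $\mathbb Z^d$-subshift can be non-amenable. They contrast this with partial results in dimension one. We prove a general theorem on each of the three questions.

### Amenability

**Theorem A.** *The automorphism group of a minimal subshift of zero entropy is amenable. So is the normalizer of its shift action.*

Cyr and Kra [CK1] proved this when $\log p_X(n)=o(n^\beta)$ for some $\beta<1/2$, and conjectured it for zero entropy. Under the hypotheses of Theorem A, Frisch and Tamuz [FT] proved that $\operatorname{Aut}(X)$ is sofic. Amenability was also known for Toeplitz subshifts [DDMP] and, without minimality, when $p_X(n)=o(n^2/\log n)$ [PS].

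### Invariant measures

For a homeomorphism $T$ of a compact metric space $X$, let $\operatorname{Aut}(X,T)$ be its centralizer in the homeomorphism group. A Borel probability measure is *characteristic* if every automorphism preserves it.

**Theorem B.** *Let $T$ be expansive. Every nonempty compact convex $\operatorname{Aut}(X,T)$-invariant set of $T$-invariant probability measures contains a characteristic measure. In particular, every subshift has a characteristic measure of maximal entropy.*

Frisch and Tamuz [FT] asked whether every subshift has a characteristic measure, and proved it for zero entropy. Existence was also known for language stable subshifts [CK2] and for further classes treated in [CCKP]. Expansiveness cannot be dropped, even for minimal systems [FSZ].

### Dimension two

**Theorem C.**

1. *There is a minimal zero-entropy $\mathbb Z^2$-subshift whose automorphism group contains $\operatorname{Aut}(\{0,1\}^{\mathbb Z})$, and hence a nonabelian free group.*
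2. *There is a zero-entropy $\mathbb Z^2$-subshift with no characteristic measure.*

Extending configurations constantly in the other directions gives such examples for every $d\ge2$. In the examples of [CP] the automorphism group is just $\mathbb Z^d$. Frisch and Tamuz knew of no subshift over any countable group that lacks a characteristic measure.

### Subgroups

**Theorem D.** *Every finitely generated virtually nilpotent group embeds in the automorphism group of a minimal subshift of polynomial complexity.*

Cyr and Kra [CK1, Theorem 1.2] proved that finitely generated torsion-free subgroups of such automorphism groups are virtually nilpotent. We therefore obtain a classification.

**Corollary.** *A finitely generated torsion-free group embeds in the automorphism group of a minimal subshift of polynomial complexity if and only if it is virtually nilpotent.*

It was open whether the discrete Heisenberg group embeds in the automorphism group of any subshift [CFKP, Question 5.1]. Callard and Salo found a distorted element of infinite order for the full shift, and asked for one in a minimal subshift [CS, Question 7.1]. Theorem D answers both questions.

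We do not settle amenability for minimal subshifts of positive entropy. Nor do we settle whether the Heisenberg group embeds in the automorphism group of a *full* shift [KR].

The four proofs are independent.

## 2. Proof of Theorem A

We use cylinder counting as in [FT], and the observation from [CK1] that a prescribed window blocks the flow of information. The new point is to apply that observation along paths of arbitrary length in a graph of cylinders. This produces Følner sets without any estimate on the growth of the group.

Let $S\subset\operatorname{Aut}(X)$ be finite and symmetric, with common range $r\ge1$. Let $\varepsilon>0$. Since the entropy is zero, there is $n\ge r$ with
$$p_X(n+2r)\le(1+\varepsilon)p_X(n).$$
Let $\mathcal P$ be the partition of $X$ according to the word $x_{[0,n)}$. It has $p=p_X(n)$ atoms.

**Step 1: for each $s\in S$, all but at most $3\varepsilon p$ atoms $C\in\mathcal P$ satisfy $sC\in\mathcal P$.**

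Form a bipartite graph between $\mathcal P$ and $s^{-1}\mathcal P$ by joining atoms that intersect. Each side has $p$ vertices, none of them isolated. Both partitions are determined by $x_{[-r,n+r)}$, so there are at most $(1+\varepsilon)p$ edges. Hence $\sum(\deg-1)\le\varepsilon p$ on each side.

At most $\varepsilon p$ atoms of $\mathcal P$ have degree at least $2$. The atoms of $s^{-1}\mathcal P$ of degree at least $2$ have at most $2\varepsilon p$ neighbours in total. Any remaining $C\in\mathcal P$ lies on an isolated edge, and therefore equals an atom of $s^{-1}\mathcal P$.

**Step 2: definition of the Følner set.**

Make $\mathcal P$ into a graph by joining $C$ to $sC$ whenever $s\in S$ and $sC\in\mathcal P$. Call a pair $(C,s)$ an *exit* if $sC\notin\mathcal P$. By Step 1, some connected component $\mathcal K$ has at most $3\varepsilon|S||\mathcal K|$ exits. Fix $C_0\in\mathcal K$ and put
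$$F=\{s_k\cdots s_1:\ k\ge0,\ s_j\in S,\ s_j\cdots s_1C_0\in\mathcal P\text{ for all }j\le k\}.$$

**Step 3: $F$ is finite.**

Suppose that $i<j$, that $\sigma^ix,\sigma^jx\in C_0$, and that $y\in X$ agrees with $x$ on $I=[i,j+n)$. Then also $\sigma^iy,\sigma^jy\in C_0$. We claim that $gx$ and $gy$ agree on $I$ for every $g\in F$.

We argue by induction along the product defining $g$. Assume that $gx$ and $gy$ agree on $I$ and that $sgC_0\in\mathcal P$.

- The points $sgx$ and $sgy$ agree on $[i+r,j+n-r)$, because $s$ has range $r$.
- They agree on $[i,i+n)$, because $\sigma^isgx$ and $\sigma^isgy$ lie in the same atom $sgC_0$.
- They agree on $[j,j+n)$ for the same reason.

Since $n\ge r$, these intervals cover $I$. This proves the claim.

By minimality there is $N$ such that every $x\in X$ admits such indices $i\in[-N,0)$ and $j\in[0,N]$. So every element of $F$ has range $N+n$. There are finitely many automorphisms of a given range.

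**Step 4: $F$ is almost invariant.**

The map $g\mapsto gC_0$ sends $F$ onto $\mathcal K$. Let $K=\{g\in F:gC_0=C_0\}$. Concatenating paths gives $FK\subset F$. If $g,g'\in F$ and $gC_0=g'C_0$, follow a path for $g'$ and then the reverse of a path for $g$. This shows $g^{-1}g'\in K$. So each fibre has the form $gK$, and $|F|=|K||\mathcal K|$.

If $g\in F$ and $sg\notin F$, then $(gC_0,s)$ is an exit. Therefore
$$\sum_{s\in S}|sF\setminus F|\le3\varepsilon|S||\mathcal K||K|=3\varepsilon|S||F|.$$
By Følner's criterion, $\operatorname{Aut}(X)$ is amenable.

If $X$ is infinite, a homeomorphism normalizing $\langle\sigma\rangle$ conjugates $\sigma$ to $\sigma^{\pm1}$. So $\operatorname{Aut}(X)$ has index at most two in the normalizer. If $X$ is finite, the normalizer is finite. ∎

## 3. Proof of Theorem B

Write $g\nu$ for the push-forward of a measure $\nu$, and $\mathbb E_s$ for the uniform average over $s\in S$.

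**Proposition 3.1.** *Let $T$ be expansive, and let $S\subset\operatorname{Aut}(X,T)$ be finite and nonempty. If $\nu$ is a $T$-invariant probability measure and $\nu=\mathbb E_s\,s\nu$, then $s\nu=\nu$ for every $s\in S$.*

The idea is as follows. If the conclusion failed, every window of length $O(k)$ would carry a fixed amount of information about the $k$-th step of a random walk. This costs about $1/k$ per site, and the harmonic series diverges. The same telescoping of entropies is used for priority encoding in information theory [ABELS].

*Proof.* Choose $\varepsilon_0>0$ such that $d(T^jx,T^jy)\le\varepsilon_0$ for all $j\in\mathbb Z$ implies $x=y$. Write $x\sim_ny$ if these inequalities hold for $|j|\le n$. By compactness,
$$\sup\{d(x,y):x\sim_ny\}\longrightarrow0\qquad(n\to\infty).$$
The maps $s^{-1}$ are uniformly continuous and commute with $T$. So there is $r\ge1$ with
$$x\sim_{n+r}y\ \Longrightarrow\ s^{-1}x\sim_ns^{-1}y\qquad(s\in S,\ n\ge0).\tag{1}$$

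Suppose the conclusion fails. Choose a continuous $f:X\to[-1,1]$ with
$$\mathbb E_s\Big|\int f\,d(s\nu)-\int f\,d\nu\Big|=4\eta>0.$$
Choose $m$ so that $x\sim_my$ implies $|f(x)-f(y)|\le\eta$. Call a finite Borel partition $\mathcal Q$ *fine* if $x\sim_my$ whenever $x$ and $y$ lie in the same atom.

For a fine partition $\mathcal Q$, put $\Delta_s=\sum_{Q\in\mathcal Q}|s\nu(Q)-\nu(Q)|$. Approximating $f$ by a function constant on atoms gives
$$\Big|\int f\,d(s\nu)-\int f\,d\nu\Big|\le2\eta+\Delta_s.$$
Thus $\mathbb E_s\Delta_s\ge2\eta$. The identity $\nu=\mathbb E_s\,s\nu$ and Pinsker's inequality now give
$$H_\nu(\mathcal Q)-\mathbb E_sH_{s\nu}(\mathcal Q)=\mathbb E_s\sum_{Q\in\mathcal Q}s\nu(Q)\log\frac{s\nu(Q)}{\nu(Q)}\ge\tfrac12\mathbb E_s\Delta_s^2\ge2\eta^2.\tag{2}$$

Fix a finite Borel partition $\mathcal P$ into sets of diameter at most $\varepsilon_0$. Put $\mathcal P_n=\bigvee_{|j|\le n}T^{-j}\mathcal P$ and
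$$\Phi(k,n)=\frac1{|S|^k}\sum_{s_1,\dots,s_k\in S}\frac{H_{s_1\cdots s_k\nu}(\mathcal P_n)}{2n+1}.$$
Then $0\le\Phi\le\log|\mathcal P|$. Each measure $s_1\cdots s_k\nu$ is $T$-invariant, and the block entropy per symbol of a stationary process is nonincreasing [Wa, Theorem 4.10]. So $\Phi(k,n)$ is nonincreasing in $n$.

Let $n_k=m+kr$ and $g=s_1\cdots s_k$. By (1), the partition $\mathcal Q=g^{-1}\mathcal P_{n_k}$ is fine. Moreover,
$$H_\nu(\mathcal Q)=H_{g\nu}(\mathcal P_{n_k}),\qquad H_{s\nu}(\mathcal Q)=H_{gs\nu}(\mathcal P_{n_k}).$$
Averaging (2) over $s_1,\dots,s_k$ yields
$$\Phi(k,n_k)\ge\Phi(k+1,n_k)+\frac{2\eta^2}{2n_k+1}\ge\Phi(k+1,n_{k+1})+\frac{2\eta^2}{2n_k+1}.$$
Summing over $k$ gives
$$\log|\mathcal P|\ge\sum_{k\ge0}\frac{2\eta^2}{2m+2kr+1}=\infty,$$
a contradiction. ∎

*Proof of Theorem B.* Let $\mathcal M$ be the given set of measures. For each finite nonempty $S\subset\operatorname{Aut}(X,T)$, the continuous affine map $\nu\mapsto\mathbb E_s\,s\nu$ has a fixed point in $\mathcal M$, by the Markov–Kakutani theorem. By Proposition 3.1, every element of $S$ preserves that measure. So the closed sets $\{\nu\in\mathcal M:g\nu=\nu\}$ have the finite intersection property. Their intersection is nonempty.

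For an expansive homeomorphism, the entropy function is affine and upper semicontinuous [Wa, Theorems 8.1 and 8.2]. Automorphisms preserve entropy. So the measures of maximal entropy form an admissible set $\mathcal M$. ∎

## 4. Proof of Theorem C

### Part 1

Let $\Gamma=\operatorname{Aut}(\{0,1\}^{\mathbb Z})$. It contains $\sigma$, and it contains a nonabelian free group [BLR]. A *strip* is a finite stack of periodic binary rows. The group $\Gamma$ acts on strips row by row. Its orbits are finite, since automorphisms preserve periods.

Enumerate the periodic binary sequences as $y_1,y_2,\dots$, and put $\mathcal F_1=\Gamma y_1$. Given $\mathcal F_j$, let $W$ be a stack of all its members. Let $\mathcal F_{j+1}$ be the $\Gamma$-orbit of the stack $(W,y_{j+1},W)$. The members of $\mathcal F_j$ have a common height $h_j$, and $h_j\to\infty$. By induction:

- every member of $\mathcal F_{j+1}$ contains every member of $\mathcal F_j$;
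- for $k\ge j$, every member of $\mathcal F_k$ is a stack of members of $\mathcal F_j$, with at most one extra row between consecutive ones.

Let $X$ consist of the configurations on $\mathbb Z^2$ each of whose finite patterns occurs in a member of some $\mathcal F_j$. It is nonempty by compactness.

Every sufficiently large square pattern of $X$ crosses the full height of a member of $\mathcal F_{j+1}$. By horizontal periodicity, any given pattern from a member of $\mathcal F_j$ therefore occurs in all sufficiently large squares. So $X$ is minimal.

For large $N$, all but at most $N/h_j+1$ rows of an $N\times N$ pattern come from the finite shift-invariant set of rows used in $\mathcal F_j$. The entropy is therefore at most $(\log2)/h_j$ for every $j$, so it is zero.

Finally, $\Gamma$ acts on $X$ row by row, by automorphisms. The action is faithful because every binary word occurs in a row of a point of $X$. ∎

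### Part 2

Let $\partial$ be the set of sequences $\xi=\xi_0\xi_1\dots$ over $\{a,b,c\}$ in which consecutive letters differ. Each letter $s$ defines an involution of $\partial$: it deletes $\xi_0$ if $\xi_0=s$, and prepends $s$ otherwise. We store $\xi$ along the classical H-tree.

A *node of order $n\ge0$* is a point of $\mathbb Z^2$ whose coordinates are both odd multiples of $2^n$. For such a node $z$, exactly one point $z+(\pm2^n,\pm2^n)$ is a node of order $n+1$. Join $z$ to it by a path that runs horizontally and then vertically. Give the $t$-th vertex of this path the *depth* $2^{n+1}-2+t$, for $0\le t\le2^{n+1}$.

We check that depth is well defined. The last vertex of a path gets the same depth as it gets as the first vertex of the next path. Let $v$ be the 2-adic valuation. Any other vertex $(i,j)$ of a path of order $n$ satisfies $n=v(j)$ if $v(i)\le v(j)$, and $n=v(i)-1$ otherwise. So the vertex determines $n$. Its depth is $2^{n+2}-2$ minus its $\ell^1$-distance to the unique node of order $n+1$ within $\ell^\infty$-distance $2^n$.

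A site of depth $k$ has a neighbour of depth $k+1$, and a neighbour of depth $k-1$ if $k>0$. Every site of $\mathbb Z^2$ is within $\ell^\infty$-distance $1$ of a site of depth $0$.

Define a configuration $x^\xi$ as follows. Sites on no path are blank. A site of depth $k$ shows $\xi_k$, a pointer to a neighbour of depth $k+1$, and a pointer to a neighbour of depth $k-1$ if $k>0$. Ties are broken by a fixed order on directions. Let $X$ be the closure of the set of all translates of all $x^\xi$.

Off the rows and columns indexed by $2^n\mathbb Z$, the configurations $x^\xi$ are periodic and take only finitely many forms. These rows and columns have density at most $2^{1-n}$. Since $n$ is arbitrary, $X$ has zero entropy.

We have $(s\xi)_k=\xi_{k+1}$ if $\xi_0=s$. Otherwise $(s\xi)_k=\xi_{k-1}$, where $\xi_{-1}=s$. Each site can read these letters within distance one. So there is a sliding block code $\phi_s$ with $\phi_s(x^\xi)=x^{s\xi}$. By continuity it is an involutive automorphism of $X$.

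Let $\tau(x)$ be the letter shown at the depth-zero sites of $x$. The function $\tau$ is continuous, and $\phi_s$ exchanges $\{\tau=s\}$ with its complement. A characteristic measure would therefore give mass $1/2$ to each of the three disjoint sets $\{\tau=a\}$, $\{\tau=b\}$ and $\{\tau=c\}$. This is impossible. ∎

## 5. Proof of Theorem D

We build a hierarchy of cellular automata in which each level simulates the next. This scheme goes back to Gács [Ga]; see also [DRS], and [Ho] for a version with a single automorphism. We also use reversible computation in the spirit of Bennett [Be].

The additional difficulty is that all relations of the group must hold exactly. We handle it by defining the simulating configuration as a function of the simulated configuration and some finite clocks. The relations are then inherited, and only locality needs checking.

### 5.1. The group

Let $G=\mathrm{UT}_m(\mathbb Z)^k\rtimes\mathrm{Sym}(k)$, with $m\ge2$. We view it as the group of block-monomial integer matrices whose nonzero blocks are $m\times m$ upper unitriangular matrices.

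It suffices to embed $G$. Indeed, a finitely generated virtually nilpotent group has a torsion-free nilpotent normal subgroup of some finite index $k$, and this subgroup embeds in some $\mathrm{UT}_m(\mathbb Z)$ [Se]. The Kaloujnine–Krasner wreath product embedding then places the whole group in $G$. All constants below depend only on $G$.

For an integer $R\ge1$, let $\delta_R$ multiply the $(a,b)$ entry of every block by $R^{b-a}$. This is conjugation by a diagonal matrix. Put
$$\|g\|_R=\max\big(\|\delta_R^{-1}(g)\|_\infty,\ \|\delta_R^{-1}(g^{-1})\|_\infty\big),$$
where $\|\cdot\|_\infty$ is the maximal absolute row sum. This function is submultiplicative and invariant under inversion. Each row contains one diagonal entry of a block, equal to $1$, and its other entries are divided by positive powers of $R$. Hence
$$0\le\|g\|_R-1\le\frac{R'}R\big(\|g\|_{R'}-1\big)\qquad(R'\le R).\tag{3}$$

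Set $\beta=2^m$, $\theta=4\beta^2$ and $B_R=\{g\in G:\|g\|_R\le\theta\}$. This is a finite symmetric set. It generates $G$, since it contains the elementary matrices of $G$ and the block permutations. We code its elements by writing their entries in binary, using $O(\log R)$ bits.

The subgroup $\Lambda_R=\delta_R(G)$ consists of the elements whose $(a,b)$ entries are divisible by $R^{b-a}$ for $a<b$. For $R\ge2$, let $Q_R$ be the image of $G$ modulo $R^m$. The group $G$ acts on $Q_R$ by left multiplication. The condition $uq\in\Lambda_R$ makes sense for $u\in G$ and $q\in Q_R$. Put
$$V(q)=\{u\in B_R:uq\in\Lambda_R\}.$$

**Lemma 5.1.** *The set $V(q)$ has at most $\kappa$ elements, for a constant $\kappa$. It contains an element $u_0$ with $\|u_0\|_R\le\beta$. It can be listed from $(R,q)$ in time polynomial in $\log R$.*

*Proof.* For unitriangular blocks $u$ and $g$ we have
$$(ug)_{ab}=g_{ab}+\sum_{a<j<b}u_{aj}g_{jb}+u_{ab}.$$
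For increasing $b$, choose $0\le u_{ab}<R^{b-a}$ to make this divisible by $R^{b-a}$. Doing so in every block of $q$ gives a block-diagonal $u_0$ with $u_0q\in\Lambda_R$. The entries of $\delta_R^{-1}(u_0)$ lie in $[0,1]$, so $\|u_0\|_R\le2^m$.

If $u\in V(q)$, then $uu_0^{-1}=\delta_R(\gamma)$ for some $\gamma\in G$ with $\|\gamma\|_1\le\theta\beta$. These $\gamma$ form a fixed finite set, and we can test each of them. ∎

We always list $V(q)$ in lexicographic order, repeating the last entry to reach length $\kappa$.

### 5.2. Simulation

A *rule of scale $R$ and cost $c$* is a map
$$f:B_R\times A^3\to A,\qquad A=\{0,1\}^c,$$
computed by a Boolean circuit with at most $c$ binary gates, where the codes of elements of $B_R$ have at most $c$ bits. For $h\in B_R$, put $f_h(y)_i=f(h,y_{i-1},y_i,y_{i+1})$.

Let $Y(f)$ be the set of $y\in A^{\mathbb Z}$ for which $f_{h_1}\cdots f_{h_l}(y)$ depends only on the product $h_1\cdots h_l$, the empty product included. This set is closed, shift-invariant and preserved by each $f_h$. The formula $hy=f_h(y)$ defines an action of $G$ on it that commutes with the shift.

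**Lemma 5.2.** *There are constants $C\ge2$ and $c_*$ with the following property. Let $c\ge c_*$, $L\ge c^5$, $R'\ge2$ and $R\ge L^3R'$ be integers. Then there is a rule $f'$ of scale $R'$ and cost $\lceil(\log R)^C\rceil$ such that every rule $f$ of scale $R$ and cost $c$ admits an injection*
$$E:Y(f)\times Q_R^{\mathbb Z}\to Y(f')$$
*with the following properties. Here block $i$ means the interval $[iL,(i+1)L)$.*

- **(a)** *$E(gy,gq)=gE(y,q)$ for $g\in G$, and $E(\sigma y,\sigma q)=\sigma^LE(y,q)$.*
- **(b)** *Block $i$ of $E(y,q)$ depends only on the pairs $(y_j,q_j)$ with $|j-i|\le3$.*
- **(c)** *At most $R^C$ symbols occur in the image of $E$, and each determines its position modulo $L$.*
- **(d)** *For fixed $q$, each block has at most $c^4$ positions at which $E(y,q)$ depends on $y$.*

Note that $f'$ does not depend on $f$.

*Proof.* We take $c_*$ large enough for the estimates below.

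**Step 1: a reversible computation.** Consider a tape with cells indexed by $[-L,2L)$. Each cell holds $K=3\kappa+1$ bits, in rows $0,\dots,3\kappa$. Reading cell by cell, we also regard the tape as a string of $3LK$ bits.

The inputs are $z_{-1},z_0,z_1\in A$ and $w_1,\dots,w_{3\kappa}\in B_R$. The outputs are the $3\kappa$ symbols $f(w_\ell,z_{-1},z_0,z_1)$.

Introduce Boolean variables $\zeta_1,\dots,\zeta_N$ for the following, in order: the constant $1$, the input bits, the gates of $3\kappa$ copies of the circuit for $f$, and the output bits. After padding, $N=O(c)$ and this layout does not depend on $f$. Every gate or output variable satisfies an equation
$$\zeta_j=\sum_{a,b<j}\pi_{jab}\,\zeta_a\zeta_b\pmod2.$$
The *program bits* $\pi_{jab}$ encode $f$.

For $0\le e<c$, put bit $e$ of $z_j$ in row $0$ of cell $jL+e$. Reserve row $\ell$ of cell $e$ for bit $e$ of output $\ell$. Put the other variables, followed by the $N\times N\times N$ array of program bits, in row $0$ of cells $c,c+1,\dots$. They fit in $[0,L)$.

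Let $W_0$ be the zero tape. Let $W_1$ be the tape holding the constant $1$, the inputs and the program bits, with zeros elsewhere.

Starting from $W_1$, perform the operations $\zeta_j\leftarrow\zeta_j+\pi_{jab}\zeta_a\zeta_b$ for the gate and output variables, in lexicographic order of $(j,a,b)$. To perform one operation, move its at most four bits to the left end of the string by adjacent transpositions, apply it, and undo the transpositions. Pad with identity steps so that every triple $(j,a,b)$ takes $24LK+1$ steps. Since $N^3(24LK+1)<L^2$, further padding gives a *run*
$$W_0,W_1,\dots,W_T,\qquad T=L^2,\qquad W_{t+1}=\gamma_t(W_t)\quad(1\le t<T).$$
It has these properties.

- Each $\gamma_t$ is an involution that involves at most two adjacent cells. It does not depend on $f$ or on the inputs.
- The operation $\gamma_t$ is found from $(t,c,L)$ by a bounded number of arithmetic operations.
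- The tape $W_T$ holds the inputs and outputs in their assigned places.
- The tape $W_t$ vanishes outside a set of at most $N+N^3$ positions, and this set does not depend on the inputs.

**Step 2: the encoding.** Define the *stage* of $u\in G$ by
$$t(u)=\Big\lfloor T\cdot\min\big(1,\max(0,\,2-\|u\|_R/\beta)\big)\Big\rfloor.$$
Thus $t(u)=T$ if $\|u\|_R\le\beta$, and $t(u)=0$ if $\|u\|_R\ge2\beta$.

Let $h\in B_{R'}$. By (3), $\|h\|_R\le1+\theta L^{-3}\le2$. If either of $\|u\|_R$ and $\|uh\|_R$ is below $2\beta$, they differ by at most $2\beta\theta L^{-3}$. As $L\ge2\theta$, we obtain
$$|t(uh)-t(u)|\le1\qquad(u\in G,\ h\in B_{R'}).\tag{4}$$

Fix $(y,q)$. For $j\in\mathbb Z$ and $u\in V(q_j)$, consider the run with
$$(z_{-1},z_0,z_1)=\big((uy)_{j-1},(uy)_j,(uy)_{j+1}\big),$$
and with $(w_\ell)$ the concatenation of the lists $V(uq_{j-1})$, $V(uq_j)$ and $V(uq_{j+1})$. *Tape $(j,u)$* is the term $W_{t(u)}$ of this run, laid over blocks $j-1,j,j+1$. Observe that the run depends only on $j$ and on the pair $(uy,uq)$.

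For $0\le e<L$, the symbol of $E(y,q)$ at position $iL+e$ records:

- the number $e$ and the three clocks $q_{i-1},q_i,q_{i+1}$;
- the program bit assigned to cell $e$, if there is one;
- the cell lying over this position in each tape $(j,u)$ with $|j-i|\le1$ and $u\in V(q_j)$, in list order.

This takes $O(\log R)$ bits, which we pad with zeros. Property (c) and the second identity in (a) follow at once. Property (b) holds because each $u\in B_R$ acts with range one. Property (d) holds because the stages depend only on $q$, and $3\kappa(N+N^3)\le c^4$.

The map $E$ is injective. Indeed, $q$ is displayed. For $u_0\in V(q_i)$ as in Lemma 5.1, tape $(i,u_0)$ is at its final stage, so it shows $(u_0y)_{i-1}$, $(u_0y)_i$ and $(u_0y)_{i+1}$. Applying $f(u_0^{-1},\cdot)$ to these symbols recovers $y_i$.

**Step 3: the local update.** Let $h\in B_{R'}$. We compute the symbol of $E(hy,hq)$ at $iL+e$ from $h$ and the three symbols of $E(y,q)$ centred at that position.

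The number $e$ and the program bit do not change. The clocks are multiplied by $h$. It remains to compute our cell of each new tape $(j,u')$, where $|j-i|\le1$ and $u'\in V(hq_j)$.

If $t(u')=0$, the cell is zero. Otherwise $\|u'\|_R<2\beta$, so $u=u'h$ belongs to $V(q_j)$. Since $(u'hy,u'hq)=(uy,uq)$, the new tape $(j,u')$ and the old tape $(j,u)$ come from the same run. By (4) there are two cases.

*Case 1: $t(u)\ge1$.* The two tapes are equal, or they differ by one known involution $\gamma_t$. The three symbols contain the cells needed to apply it.

*Case 2: $t(u)=0$ and $t(u')=1$.* We must produce our cell of $W_1$. The constant, the program bits and the bits of the $w_\ell$ lie in the middle block of the tape, so they concern us only when $j=i$. In that case they are displayed, or computable from $u$ and the three clocks. The only other bit needed is bit $e$ of $(uy)_i$, when $e<c$.

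Take $u_0\in V(q_i)$ with $\|u_0\|_R\le\beta$. The old tape $(i,u_0)$ is at its final stage. The element $w=uu_0^{-1}$ satisfies
$$w(u_0q_j)=uq_j\in\Lambda_R,\qquad\|w\|_R\le\|u'\|_R\|h\|_R\|u_0\|_R\le4\beta^2=\theta.$$
So $w\in V(u_0q_j)$. It is therefore one of the inputs $w_\ell$ of tape $(i,u_0)$, and we can compute $\ell$ from the clocks. Row $\ell$ of our own cell of that tape holds bit $e$ of
$$f\big(w,(u_0y)_{i-1},(u_0y)_i,(u_0y)_{i+1}\big)=(wu_0y)_i=(uy)_i.$$
This is the required bit.

The procedure never evaluates $f$. It uses only Lemma 5.1 and arithmetic on integers of $O(\log R)$ bits, so it runs in time polynomial in $\log R$. It is therefore computed by a circuit with at most $(\log R)^C$ gates. Let $f'$ be the resulting rule.

We have shown that $f'_hE(y,q)=E(hy,hq)$ for $h\in B_{R'}$. Hence the image of $E$ lies in $Y(f')$, and (a) holds. ∎

### 5.3. The minimal subshift

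**Parameters.** For $n\ge0$, put
$$L_n=L_0^{D^n},\qquad R_n=L_n^4,\qquad c_n=\lceil(\log R_{n+1})^C\rceil,\qquad Q_n=Q_{R_n}.$$
Since $|Q_R|$ is bounded by a fixed power of $R$, we can choose a constant integer $D\ge4$ with $L_{n+1}\ge2|Q_n|^2$. Then choose $L_0$ so large that, for all $n$, we have $c_n\ge\max(c_*,20)$ and $L_n\ge c_n^5$, and the codes of $B_{R_n}$ fit in $c_n$ bits.

For $n\ge1$, apply Lemma 5.2 to $(c_n,L_n,R_n,R_{n-1})$. It gives a rule $f_{n-1}$ of scale $R_{n-1}$ and cost $c_{n-1}$. Put $Y_n=Y(f_n)$. Each $Y_n$ is nonempty, because $f_n$ simulates the trivial rule $(h,z_{-1},z_0,z_1)\mapsto z_0$. Taking $f=f_n$ in the lemma gives maps
$$E_n:Y_n\times Q_n^{\mathbb Z}\to Y_{n-1}.$$

For $n\ge1$, choose a word $\tau_n(0),\dots,\tau_n(L_{n+1}-1)$ over $Q_n$ in which every ordered pair occurs consecutively. Put $P_0=1$ and $P_n=L_1\cdots L_n$.

**Skeletons.** A *skeleton* consists of the following data.

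- Nested partitions of $\mathbb Z$ into intervals of length $P_n$, called *$n$-intervals*, for $n\ge0$.
- A label $q(I)\in Q_n$ on every $n$-interval $I$, for $n\ge1$.

We require that the $e$-th $n$-interval inside an $(n+1)$-interval $J$ has label $\overline{q(J)}\,\tau_n(e)$. Here the bar denotes reduction $Q_{n+1}\to Q_n$.

The skeletons form a nonempty compact metrizable space $Z$, in which convergence means eventual agreement on finitely many levels and sites. Translation acts on $Z$. So does $G$, by left multiplication on labels, and the two actions commute. The action of $G$ is faithful because $R_n\to\infty$.

Translation on $Z$ is minimal. Indeed, for large $n$, a given finite piece of a skeleton is determined by the labels of two consecutive $n$-intervals. Every pair of labels occurs inside every $(n+1)$-interval of every skeleton.

**Fillings.** A *filling* of a skeleton assigns a symbol to every $n$-interval, for every $n\ge0$. The sequence of level-$n$ symbols must lie in $Y_n$. For $n\ge1$, the map $E_n$ must send the level-$n$ symbols and labels to the level-$(n-1)$ symbols, with its blocks aligned to the $n$-intervals.

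Let $\widehat X$ be the compact space of filled skeletons. By (a), translation and $G$ act on it, and the actions commute. Every skeleton has a filling: start from a point of $Y_n$, encode downwards, and pass to a limit as $n\to\infty$.

By (c) and the injectivity of $E_n$, the level-$(n-1)$ symbols determine the $n$-intervals, their labels and their symbols. So projection to level $0$ identifies $\widehat X$ with a subshift on which $G$ acts by automorphisms.

For an $n$-interval $I$, let $\mathcal N(I)$ be the nine $n$-intervals centred at $I$. If $I'\subset I$ is an $(n-1)$-interval, then $\mathcal N(I')$ lies in $I$ and its two neighbours. By (b), the symbols and labels on $\mathcal N(I)$ determine those on $\mathcal N(I')$. Iterating gives:

$(*)$ *The symbols and labels on $\mathcal N(I)$ determine the symbols of all intervals contained in $I$.*

**There is a unique minimal subsystem.** Take two minimal subsystems of $\widehat X$ for translation. Both project onto $Z$, so they contain fillings $x$ and $x'$ of the same skeleton.

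An $(n+1)$-interval contains $L_{n+1}\ge c_{n+1}^5$ intervals of level $n$. By (d), the fillings $x$ and $x'$ differ on at most $c_{n+1}^4$ of them. So they agree on nine consecutive ones. By $(*)$, their level-$0$ sequences agree on an interval of length $P_n$. This holds for every $n$, so the two minimal subsystems intersect, and hence coincide.

Call this subsystem $X$. By uniqueness it is $G$-invariant. The action of $G$ on $X$ is faithful, since $X$ maps equivariantly onto $Z$.

**Complexity.** Let $P_{n-1}<\ell\le P_n$, with $n\ge2$. A word of length $\ell$ lies within two consecutive $n$-intervals. By $(*)$, it is determined by its offset and by the symbols and labels of ten consecutive $n$-intervals. By (c),
$$p_X(\ell)\le P_n\big(R_{n+1}^C|Q_n|\big)^{10}.$$
Since $P_n\le L_n^2$, the right side is bounded by a fixed power of $L_{n-1}$. Also $L_{n-1}\le P_{n-1}<\ell$. Thus $X$ has polynomial complexity. ∎
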